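\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\nF}[1]{\left\|#1\right\|_F}
\newcommand{\nw}[1]{\left\|#1\right\|_*}
\newcommand{\iprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\HH}{\mathcal{H}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\title{Optimal approximation of the average of matrices of bounded rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If the identity operator on $\R^d$ is an average of positive semi-definite matrices of norm at most $\gamma$, then, by Rudelson's theorem, it is $\varepsilon$-close to the average of $C\gamma\varepsilon^{-2}\ln d$ of them. Ivanov, Nasz\'odi and Polyanskii asked what happens when the matrices have rank at most $r$.

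First, we find the answer in all four parameters: for $\gamma\geq 4d/r$ and small $\varepsilon$, the number of matrices needed is of order $\gamma\min\{\varepsilon^{-2}\ln(2+r\varepsilon^2),\ \varepsilon^{-1}\sqrt{dr}\}$. The upper bound extends to non-symmetric matrices and to the stable rank.

Next, as the main tool, we show that any symmetric matrices with $\|\sum A_i^2\|\leq\nu^2$ and Hilbert--Schmidt norms at most $F$ have a signed sum of norm at most $C\nu\sqrt{\ln(2+F^2/\nu^2)}$. This is optimal for all $\nu$ and $F$. It contains the matrix Spencer theorem, and it improves the known higher rank Kadison--Singer bounds.

Finally, we apply the results to contact points of convex bodies.
\end{abstract}

\maketitle

\section{Introduction}

All matrices below are real. We write $\norm{A}$ for the operator norm, $\nF{A}$ for the Hilbert--Schmidt norm, and $A\preceq B$ if $B-A$ is positive semi-definite. The Euclidean norm of a vector $x$ is $|x|$, the diad $u\otimes v$ maps $x$ to $\iprod{u}{x}v$, and $[k]=\{1,\ldots,k\}$. The size $|\sigma|$ of a multiset $\sigma$ is counted with multiplicities. The letters $c$ and $C$ stand for positive universal constants.

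Suppose that the identity operator $I$ on $\R^d$ is a convex combination of positive semi-definite matrices of norm at most $\gamma$. Rudelson's argument \cite{Ru99} shows that the average of a \emph{random} sample of $C\gamma\varepsilon^{-2}\ln d$ of them is $\varepsilon$-close to $I$ in expectation, see \cite{Ol10} and \cite[Theorem~1.1]{INP20}. For matrices of rank one, a \emph{well chosen} sample needs no logarithm, as we know from the works of Batson, Spielman and Srivastava \cite{BSS14}, Marcus, Spielman and Srivastava \cite{MSS15}, and Friedland and Youssef \cite{FY17}. Ivanov, Nasz\'odi and Polyanskii \cite[Theorem~1.2]{INP20} proved that, for matrices of arbitrary rank, $c\gamma\varepsilon^{-1}\ln d$ terms may be necessary, and they posed the problem of finding the dependence on the rank.

\begin{defn}
Let $N(d,r,\gamma,\varepsilon)$ be the least integer $N$ with the following property. Whenever $Q_1,\ldots,Q_m$ are positive semi-definite $d\times d$ matrices of rank at most $r$ and norm at most $\gamma$ with $I\in\conv\{Q_i\}$, there is a non-empty multi-subset $\sigma$ of $[m]$ such that $|\sigma|\leq N$ and
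\[
\norm{\frac{1}{|\sigma|}\sum_{i\in\sigma}Q_i-I}\leq\varepsilon.
\]
\end{defn}

Comparing traces, one sees that such matrices exist only if $\gamma\geq d/r$.

Two recent discrepancy theorems bear on this problem. Kathuria \cite{Ka26b}, Song and Yue \cite{SY26}, and Bansal \cite{Ba26} showed that positive semi-definite matrices of rank at most $r$ with $\sum A_i=I$ and $\norm{A_i}\leq\delta$ have a signed sum of norm at most $C\sqrt{\delta\ln(2r)}$. Akbas and Sra \cite[Section~3.1]{AS26b} showed that arbitrary symmetric matrices have a signed sum of norm at most $C(\|\sum A_i^2\|^{1/2}+\max\nF{A_i})$. By repeated halving, these results yield, respectively,
\begin{equation}\label{eq:known}
N\leq \frac{C\gamma\ln(2r)}{\varepsilon^2}
\quad\mbox{ and }\quad
N\leq \frac{C\gamma(1+\sqrt{r\varepsilon^2})}{\varepsilon^2}.
\end{equation}
The first one is of the right order when $\varepsilon$ is a fixed small number. In general, neither is sharp. Our main result determines $N$ up to a universal factor.

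\begin{thm}\label{thm:main}
Let $d\geq2$, $1\leq r\leq d$, $\gamma\geq 4d/r$ and $0<\varepsilon\leq 1/18$. Then
\[
c\gamma\min\left\{\frac{\ln(2+r\varepsilon^2)}{\varepsilon^2},\frac{\sqrt{dr}}{\varepsilon}\right\}
\leq N(d,r,\gamma,\varepsilon)\leq
C\gamma\min\left\{\frac{\ln(2+r\varepsilon^2)}{\varepsilon^2},\frac{\sqrt{dr}}{\varepsilon}\right\}.
\]
The upper bound holds for all $\gamma\geq d/r$ and $0<\varepsilon<1$.
\end{thm}

For instance, if $r\varepsilon^2=\ln^2r$, then both bounds in \eqref{eq:known} are of order $\gamma\varepsilon^{-2}\ln r$, whereas the truth is $\gamma\varepsilon^{-2}\ln\ln r$. For $r=d$, the lower bound sharpens that of \cite{INP20}.

The upper bound requires neither positivity, nor symmetry, nor small rank. The next theorem is the existence counterpart of \cite[Theorems~1.1 and 3.2]{INP20}, where the factor $\ln d$ appears.

\begin{thm}\label{thm:general}
Let $0<\varepsilon<1$, and let $Q_1,\ldots,Q_k$ be independent random $d\times d$ matrices, each taking finitely many values, with $\norm{Q_j}\leq\gamma$ and $\nF{Q_j}^2\leq r\gamma^2$. Set
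\[
A=\frac1k\sum_{j=1}^k\EE Q_j
\quad\mbox{ and }\quad
b=\frac{1}{2\gamma}\norm{\frac1k\sum_{j=1}^k\EE\left(Q_jQ_j^T+Q_j^TQ_j\right)}.
\]
If
\[
k\geq C\gamma\min\left\{\frac{(1+b)\ln(2+r\varepsilon^2)}{\varepsilon^2},\frac{\sqrt{dr}}{\varepsilon}\right\},
\]
then $\big\|\frac1k\sum_{j}Q_j-A\big\|\leq\varepsilon$ with positive probability.
\end{thm}

The second term of the minimum is a quick consequence of Banaszczyk's theorem \cite{Ban98}. The first one rests on the following result, whose proof takes up most of the paper.

\begin{thm}\label{thm:signs}
Let $\nu,F>0$, and let $A_1,\ldots,A_n$ be symmetric $d\times d$ matrices with $\big\|\sum_iA_i^2\big\|\leq\nu^2$ and $\nF{A_i}\leq F$ for all $i\in[n]$. Then there are signs $\theta_i\in\{-1,1\}$ such that
\[
\norm{\sum_{i=1}^n\theta_iA_i}\leq C\nu\sqrt{\ln\left(2+\frac{F^2}{\nu^2}\right)}.
\]
For every pair $\nu,F$, this bound is optimal up to the value of $C$.
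\end{thm}

Thus, the linear dependence on $F/\nu$ in the theorem of Akbas and Sra becomes the square root of a logarithm. We point out three special cases.
\begin{enumerate}
\item If $A_i\succeq0$, $\sum A_i=I$, $\norm{A_i}\leq\delta$ and $\rank A_i\leq r$, then the bound is $C\sqrt{\delta\ln(2+r\delta)}$, in place of $C\sqrt{\delta\ln(2r)}$.
\item For any symmetric matrices of rank at most $r$, the bound is $C\nu\sqrt{\ln(2r)}$. The case $r=1$ is due to Kyng, Luh and Song \cite{KLS20}. For higher ranks, \cite{Ba26} assumes that $A_i\succeq0$, and has the larger matrix $\sum\norm{A_i}A_i$ in place of $\sum A_i^2$.
\item If $\norm{A_i}\leq1$, then the bound is $C\sqrt{n\ln(2+d/n)}$. This is the matrix Spencer theorem, proved by Akbas and Sra \cite{AS26a} for $d\leq n$, and by Kathuria \cite{Ka26a} in general.
\end{enumerate}
Unlike \cite{Ka26b,SY26,Ba26}, we give no efficient algorithm for finding the signs.

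We turn to the geometric application. When a convex body $K$ has maximum volume among its affine images in another body, then, after a translation, there are contact pairs $u_i\in K$, $v_i\in K^\circ$ and weights $\alpha_i>0$ of sum one such that
\begin{equation}\label{eq:john}
\iprod{u_i}{v_i}=1,\qquad \sum_{i=1}^m\alpha_iu_i\otimes v_i=\frac1dI,\qquad \sum_{i=1}^m\alpha_iu_i=\sum_{i=1}^m\alpha_iv_i=0,
\end{equation}
see \cite{GLMP04}. Here $K^\circ$ is the polar of $K$. Let $B_2^d$ denote the Euclidean unit ball.

\begin{cor}\label{cor:john}
Let $B_2^d\subseteq K\subseteq RB_2^d$ with $R\leq2$, and let $u_i\in K$, $v_i\in K^\circ$ satisfy \eqref{eq:john}. If $0<\varepsilon<1$ and $k\geq Cd\,(1+d(R-1))/\varepsilon^2$, then there is a multi-subset $\sigma$ of $[m]$ of size $k$ with
\[
\norm{\frac dk\sum_{i\in\sigma}u_i\otimes v_i-I}\leq\varepsilon,\qquad
\frac1k\left|\sum_{i\in\sigma}u_i\right|\leq\frac{\varepsilon}{\sqrt d},\qquad
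\frac1k\left|\sum_{i\in\sigma}v_i\right|\leq\frac{\varepsilon}{\sqrt d}.
\]
\end{cor}

So $Cd/\varepsilon^2$ pairs suffice for $R=1+1/d$. In \cite{INP20}, $Cd\ln d/\varepsilon^2$ pairs are used for $R=1+1/d^2$.

The proof of Theorem~\ref{thm:signs} builds on the method of Akbas and Sra \cite{AS26a,AS26b}. From them we take the Gaussian measure tilted by a spectral barrier which is weak in the bulk and strong near the edge, the Poincar\'e inequality weighted by a tensor product of resolvents, and the passage from Fisher information to signs through the theorem of Guo, Fang and Lu \cite{GFL26}. Two ingredients are added. We use a more singular barrier, which allows us to square the resolvents, and thus leaves room for H\"older's inequality. This gives a Gaussian tail estimate, but only for traces, so it depends on the dimension. To remove the dimension, we split the matrices into a band part and a triangular part, in a way that depends on the dual variable of a minimax argument.

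The tilted measure is studied in Section~\ref{sec:measure}, and the bound of Theorem~\ref{thm:signs} is proved in Section~\ref{sec:signs}. Section~\ref{sec:upper} contains the proofs of Theorem~\ref{thm:general}, Corollary~\ref{cor:john} and the upper bound in Theorem~\ref{thm:main}. All lower bounds are in Section~\ref{sec:lower}.

\section{A tilted Gaussian measure}\label{sec:measure}

The \emph{dilation} of a matrix $T$ is the symmetric matrix $\widehat T=\begin{pmatrix}0&T^T\\T&0\end{pmatrix}$. It has the same norm as $T$, and its spectrum is symmetric about zero.

In this section, $B_1,\ldots,B_n$ are $D\times D$ matrices with a common block diagonal structure, every block being a dilation, and
\begin{equation}\label{eq:s}
\sum_{i=1}^nB_i^2\preceq s^2I,\qquad 0<s\leq\frac1{80}.
\end{equation}
For $x\in\R^n$, set $Y=Y(x)=\sum x_iB_i$. On $\Omega=\{x:\norm{Y(x)}<1\}$, set $G=(I-Y)^{-1}$.

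Fix $0<\eta\leq1$ and put $\beta=800/\eta$. Choose a smooth $\chi:\R\to[0,1]$ which equals $0$ on $(-\infty,1/4]$ and $1$ on $[1/2,\infty)$, and define $\phi\geq 0$ on $(-\infty,1)$ by
\[
\phi(0)=\phi'(0)=0,\qquad \phi''(t)=\frac{2(\eta+\beta\chi(t))}{(1-t)^3}.
\]
The function $\Psi(x)=|x|^2/2+\tr\phi(Y(x))$ is smooth, even and convex on $\Omega$. Let $\mu$ be the probability measure whose density $f$ is proportional to $e^{-\Psi}$ on $\Omega$, and vanishes elsewhere. In this section, $\EE$ is the expectation with respect to $\mu$. Note that $f$ is at most a constant multiple of $\exp(-|x|^2/2-\beta\norm{G})$, while the derivatives of $\Psi$ grow polynomially in $|x|$ and $\norm G$. Hence $f$ is smooth on $\R^n$, and all integrals below converge.

We will use Harg\'e's inequality \cite{Ha04}: if a probability measure has an even log-concave density with respect to the standard Gaussian measure, then the mean of any convex function with respect to it is at most the Gaussian mean. It applies to $\mu$.

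At a given $x\in\Omega$, we write matrices in an orthonormal eigenbasis of $Y$ compatible with the blocks. Let $\lambda_a\in(-1,1)$ be the eigenvalues, and let $g_a=1/(1-\lambda_a)>1/2$. By the standard formula for the Hessian of a trace function,
\begin{equation}\label{eq:hess}
\partial_{ij}\Psi=\delta_{ij}+\sum_{a,b}H_{ab}(B_i)_{ab}(B_j)_{ab},
\end{equation}
where $H_{ab}$ is the mean value of $\phi''$ between $\lambda_a$ and $\lambda_b$. The mean value of $2(1-t)^{-3}$ on the same interval is $h_{ab}=g_ag_b(g_a+g_b)$. We have $H_{ab}\geq\eta h_{ab}$, with equality if $\lambda_a,\lambda_b\leq1/4$, and $H_{ab}\leq(\eta+\beta)h_{ab}$. Moreover,
\begin{equation}\label{eq:edge}
H_{ab}\geq\tfrac34\beta h_{ab}\quad\mbox{ if }\max\{\lambda_a,\lambda_b\}\geq\tfrac34.
\end{equation}
Indeed, if $\lambda_a\geq3/4$ and $\lambda_b<1/2$, then the integral of $2(1-t)^{-3}$ over $[1/2,\lambda_a]$ is $g_a^2-4\geq\frac34(g_a^2-g_b^2)$. If both eigenvalues are at least $1/2$, then \eqref{eq:edge} is clear.

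\subsection{A weighted Poincar\'e inequality}
For a map $u$ from $\R^n$ to the $D\times D$ matrices, define
\[
\nw{u}^2=\EE\nF{GuG}^2\quad\mbox{ and }\quad\nw{\nabla u}^2=\sum_{i=1}^n\nw{\partial_iu}^2.
\]
We begin with a curvature estimate for the weight $G^2$.

\begin{lem}\label{lem:curv}
Let $J_i=G^{-2}\partial_i(G^2)$. At every point of $\Omega$, and for all $z_1,\ldots,z_n\in\R^D$,
\[
\sum_{i,j}\iprod{G(\partial_jJ_i)G^{-1}z_i}{z_j}\leq\frac14\sum_{i,j}\partial_{ij}\Psi\iprod{z_i}{z_j}.
\]
\end{lem}

\begin{proof}
Since $\partial_iG=GB_iG$, we have $J_i=G^{-1}B_iG^2+B_iG$, and
\[
G(\partial_jJ_i)G^{-1}=-GB_jB_iG+B_iGB_jG+B_iG^2B_j+GB_iGB_j.
\]
The first term contributes $-|\sum_iB_iGz_i|^2\leq0$. With $Z_{bac}=\sum_j(B_j)_{ba}(z_j)_c$, the other three contribute
\begin{equation}\label{eq:triples}
\sum_{a,b,c}\kappa_{abc}Z_{bac}Z_{bca},\quad\mbox{ where }\kappa_{abc}=g_b(g_a+g_b+g_c).
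\end{equation}
On the other hand, by \eqref{eq:hess},
\[
\sum_{i,j}\partial_{ij}\Psi\iprod{z_i}{z_j}=\sum_i|z_i|^2+\sum_{a,b,c}H_{ab}Z_{bac}^2.
\]

First, consider the triples with $\lambda_a,\lambda_b,\lambda_c<3/4$. Let $P$ be the spectral projection of $Y$ for $(-1,3/4)$, and let $G_0=PG$, so that $\norm{G_0}\leq4$. These triples contribute
\[
\sum_{i,j}\Big(\iprod{G_0B_jG_0z_i}{B_iPz_j}+\iprod{G_0^2B_jPz_i}{B_iPz_j}+\iprod{G_0B_jPz_i}{B_iG_0z_j}\Big)
\]
to \eqref{eq:triples}. By the Cauchy--Schwarz inequality and \eqref{eq:s}, this is at most $48s^2\sum|z_i|^2\leq\frac14\sum|z_i|^2$.

For any other triple, \eqref{eq:edge} applies to one of the pairs $(a,b)$ and $(b,c)$, and hence $H_{ab}H_{bc}\geq\frac34\beta\eta\,h_{ab}h_{bc}=600h_{ab}h_{bc}$. As $g_a,g_b,g_c>1/2$, we have
\[
h_{ab}h_{bc}=g_b^2g_ag_c(g_a+g_b)(g_b+g_c)\geq\tfrac14g_b^2\max\{g_a,g_b,g_c\}^2\geq\tfrac1{36}\kappa_{abc}^2.
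\]
Thus, $\kappa_{abc}\leq\frac14\sqrt{H_{ab}H_{bc}}$, and by the inequality of arithmetic and geometric means, these triples contribute at most $\frac14\sum H_{ab}Z_{bac}^2$.
\end{proof}

A curvature bound for a matrix weight implies a Poincar\'e inequality. This is due to Cordero-Erausquin \cite{CE19}, see \cite[Section~2.1]{AS26a} for convex domains. We include the argument in the case that we need.

\begin{lem}\label{lem:poincare}
For every polynomial map $u$, there is a constant matrix $\xi$ such that $\nw{u-\xi}\leq\sqrt2\nw{\nabla u}$.
\end{lem}

\begin{proof}
Identify $D\times D$ matrices with $\R^D\otimes\R^D$, and set $M=fG^2\otimes G^2$, so that $\nw{u}^2=\int\iprod{Mu}{u}$. Let
\[
\Gamma_i=M^{-1}\partial_iM=-(\partial_i\Psi)I\otimes I+J_i\otimes I+I\otimes J_i.
\]
Given $y_1,\ldots,y_n\in\R^D\otimes\R^D$, we apply Lemma~\ref{lem:curv} to the columns and to the rows of the matrices $(G\otimes G)y_i$, and obtain
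\begin{equation}\label{eq:nakano}
-\sum_{i,j}\iprod{M(\partial_j\Gamma_i)y_i}{y_j}\geq\frac12\sum_{i,j}\partial_{ij}\Psi\iprod{My_i}{y_j}\geq\frac12\sum_i\iprod{My_i}{y_i}.
\end{equation}

For large $R$, the set $O=\{\Psi<R\}$ is a smooth bounded convex domain whose closure lies in $\Omega$. Write $|y|_M^2=\iprod{My}{y}$, and choose $\xi$ with $\int_OM(u-\xi)=0$. Let $L=M^{-1}\sum_i\partial_iM\partial_i=\sum_i(\partial_i^2+\Gamma_i\partial_i)$. By the Lax--Milgram theorem and elliptic regularity, the equation $Lp=u-\xi$ has a solution $p$, smooth on the closure of $O$, whose normal derivative vanishes on $\partial O$. We have $\partial_jLp=L\partial_jp+\sum_i(\partial_j\Gamma_i)\partial_ip$, so two integrations by parts give
\[
\int_O|Lp|_M^2=\int_O\sum_{i,j}|\partial_{ij}p|_M^2+\int_{\partial O}\sum_lk_l|\partial_{\tau_l}p|_M^2-\int_O\sum_{i,j}\iprod{M(\partial_j\Gamma_i)\partial_ip}{\partial_jp}.
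\]
Here $k_l\geq0$ and $\tau_l$ are the principal curvatures and directions of $\partial O$, and the boundary term is computed by differentiating the boundary condition along $\tau_l$. By \eqref{eq:nakano}, we get $\int_O\sum_i|\partial_ip|_M^2\leq2\int_O|u-\xi|_M^2$. Therefore,
\[
\int_O|u-\xi|_M^2=-\int_O\sum_i\iprod{M\partial_iu}{\partial_ip}\leq\sqrt2\nw{\nabla u}\left(\int_O|u-\xi|_M^2\right)^{1/2}.
\]
Finally, let $R\to\infty$, and note that $\xi$ converges to $(\int_\Omega M)^{-1}\int_\Omega Mu$.
\end{proof}

\begin{lem}\label{lem:boot}
For every constant matrix $\xi$ and every polynomial map $u$, we have
\[
\nw{\xi}\leq2\nF{\xi}\quad\mbox{ and }\quad\nw{u-\EE u}\leq13\nw{\nabla u}.
\]
In particular, for constant matrices $\xi_i$,
\begin{equation}\label{eq:linear}
\nw{\sum_ix_i\xi_i}\leq26\left(\sum_i\nF{\xi_i}^2\right)^{1/2}.
\end{equation}
\end{lem}

\begin{proof}
Let $m$ be the maximum of $\nw{\xi}$ over constant matrices with $\nF{\xi}=1$. Since $\norm{G^{-1}}\leq2$, the matrix $\xi$ given by Lemma~\ref{lem:poincare} satisfies $\nF{\EE u-\xi}\leq4\nw{u-\xi}$. Hence,
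\begin{equation}\label{eq:centered}
\nw{u-\EE u}\leq\sqrt2(1+4m)\nw{\nabla u}.
\end{equation}
It remains to show that $m\leq2$. Let $\nF{\xi}=1$, and write
\[
\xi=G^{-1}\xi G^{-1}+Y\xi+\xi Y-Y\xi Y.
\]
As $\mu$ is even, $\EE Y=0$. By \eqref{eq:centered} and \eqref{eq:s}, both $\nw{Y\xi}$ and $\nw{\xi Y}$ are at most $\sqrt2(1+4m)ms$. Since $Y$ is a contraction that commutes with $G$, the same bound holds for $\nw{Y\xi Y}$. Thus,
\[
m\leq1+3\sqrt2(1+4m)ms,
\]
which excludes $m=2$, because $s\leq1/80$. All of this applies to the matrices $tB_i$ for every $t\in[0,1]$. The corresponding number $m(t)$ is continuous in $t$ by dominated convergence, and $m(0)=1$. It follows that $m(1)<2$.
\end{proof}

\subsection{Fisher information}
Let $\Pi$ be the spectral projection of $Y$ for $(1/4,1)$. For a symmetric matrix $B$, let $\HH(B)$ be the sum of $h_{ab}B_{ab}^2$ over the pairs $(a,b)$ with $\max\{\lambda_a,\lambda_b\}>1/4$. Note that $\HH(B_i)$ is the sum of the contributions of the diagonal blocks of $B_i$. Integrating by parts, and using \eqref{eq:hess}, the inequality $h_{ab}\leq4g_a^2g_b^2$ and Lemma~\ref{lem:boot}, we obtain
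\begin{equation}\label{eq:fisher}
\int_\Omega\frac{(\partial_if)^2}{f}=\EE\,\partial_{ii}\Psi\leq1+16\eta\nF{B_i}^2+\beta\,\EE\HH(B_i).
\end{equation}
We estimate the last term in two ways. In the next two lemmas, we fix one diagonal block, and a prime denotes the restriction to it.

\begin{lem}\label{lem:band}
Suppose that the block has size $D'$, and that $\sum_iw_i(B_i')^2\preceq\omega I$ for some $w_i\geq0$. Then
\[
\sum_iw_i\,\EE\HH(B_i')\leq12\,\omega D'e^{-1/(128s^2)}.
\]
\end{lem}

\begin{proof}
Since $h_{ab}\leq2\max\{g_a,g_b\}^3$, we have $\HH(B_i')\leq4\tr\big((G')^3\Pi'(B_i')^2\big)$. By H\"older's inequality, the sum in question is at most
\[
4\omega\,\EE\tr\big((G')^3\Pi'\big)\leq4\omega\left(\EE\tr(G')^4\right)^{3/4}\left(\EE\tr\Pi'\right)^{1/4}.
\]
Lemma~\ref{lem:boot}, applied to the projection onto the block, gives $\EE\tr(G')^4\leq4D'$. Next, the function $\tr e^{tY'}$ is convex in $x$, and its Gaussian mean is at most $\tr\exp(\frac{t^2}2\sum(B_i')^2)$, see \cite{Ol10,Tr12}. By Harg\'e's inequality, with $t=1/(4s^2)$,
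\[
\EE\tr\Pi'\leq e^{-t/4}\,\EE\tr e^{tY'}\leq D'e^{-t/4+t^2s^2/2}=D'e^{-1/(32s^2)}.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:triangular}
Suppose that $B_i'=\widehat T_i$, where $\sum_iT_iT_i^T\preceq\rho^2I$. Then, for all $i\in[n]$,
\[
\EE\HH(B_i')\leq C\rho^2\nF{B_i'}^2.
\]
\end{lem}

\begin{proof}
The block acts on a direct sum $V_1\oplus V_2$, each $B_i$ maps $V_1$ to $V_2$ and $V_2$ to $V_1$, and $\sum_i|B_iy|^2\leq\rho^2|y|^2$ for $y\in V_2$. Since $h_{ab}\leq4g_a^2g_b^2$, we have $\EE\HH(B_i')\leq8\nw{\Pi B_i'}^2$. So it suffices to prove that $\nw{\Pi\xi}\leq C\rho\nF{\xi}$ for every constant matrix $\xi$ whose columns are all in $V_1$, or all in $V_2$.

If the columns are in $V_2$, then $\nw{\Pi\xi}\leq4\nw{Y\xi}\leq104\rho\nF{\xi}$ by \eqref{eq:linear}.

Let $m_1$ be the maximum of $\nw{\Pi\xi}$ over the matrices with columns in $V_1$ and $\nF{\xi}=1$, and let $\xi$ be a maximizer. The matrix $\Sigma=\EE Y^2$ leaves $V_1$ invariant, and $\norm{\Sigma}\leq s^2$ by Harg\'e's inequality. The map $u=(Y^2-\Sigma)\xi$ has mean zero, and
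\[
\partial_iu=\sum_jx_j(B_iB_j+B_jB_i)\xi,\quad\mbox{ where }\quad\sum_{i,j}\nF{B_iB_j\xi}^2\leq\rho^2s^2.
\]
By Lemma~\ref{lem:boot}, $\nw{u}\leq13\cdot26\cdot2\rho s\leq9\rho$. Consequently,
\[
m_1=\nw{\Pi\xi}\leq16\nw{\Pi Y^2\xi}\leq16\nw{u}+16\nw{\Pi\Sigma\xi}\leq144\rho+16s^2m_1,
\]
and thus $m_1\leq C\rho$.
\end{proof}

\section{Choosing the signs -- Proof of the bound in Theorem~\ref{thm:signs}}\label{sec:signs}

For a probability measure $P$ on a Euclidean space, let $\Delta(P,v)\in[0,1]$ be the total variation distance between $P$ and its translate by $v$. The following lemma is the form that Karingula and Lovett \cite[Lemma~1.4]{KL26} gave to the balancing principle of \cite{GFL26}. They work with finitely supported measures, so we repeat their argument.

\begin{lem}\label{lem:shift}
Let $P$ be a compactly supported probability measure on $\R^D$ with barycenter $p$. If $\Delta(P,6v_i)\leq1/3$ for all $i\in[n]$, then $p+\sum_i\theta_iv_i\in\conv\supp P$ for some signs $\theta_i$.
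\end{lem}

\begin{proof}
We use induction on $n$, for all $D$ at once. The case $n=0$ is clear. Let $K=\conv\supp P$ and $v=3v_n$, and let $P_\pm$ be the translates of $P$ by $\pm v$. Define a probability measure $S$ on $\R^{D+1}$ by placing $\frac12\max\{P_+,P_-\}$ at height $0$ and $\frac12\min\{P_+,P_-\}$ at height $1$. Its barycenter is $(p,t)$, where $t=\frac12(1-\Delta(P,2v))\in[1/3,1/2]$. Sorting a pair of numbers does not increase $\ell_1$ distances, so $\Delta(S,(6v_i,0))\leq\Delta(P,6v_i)$. By induction, there is a point $z=p+\sum_{i<n}\theta_iv_i$ with $(z,t)\in\conv\supp S$. This means that
\[
z=(1-t)y_0+ty_1,\quad\mbox{ where } y_0\in K+[-v,v]\mbox{ and } y_1\pm v\in K.
\]
Hence, $z+\lambda v\in K$ for all $\lambda$ in an interval of half-length $t\geq1/3$ whose midpoint has absolute value at most $1-t\leq2/3$. Such an interval contains $1/3$ or $-1/3$.
\end{proof}

Let $A_1,\ldots,A_n$ be as in Theorem~\ref{thm:signs}, and put $\tau=F/\nu$. We choose
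\[
s=\frac{c_0}{\sqrt{\ln(2+\tau^2)}},\qquad \eta=e^{-1/(768s^2)},\qquad \Lambda=\eta^{-2},
\]
where $c_0$ is a small universal constant. In particular, $s\leq1/80$ and $\Lambda\geq4$. By homogeneity, we may assume that $\nu=s/4$, and then $F\leq\tau$. Set
\[
K=\left\{x\in\R^n:\ \Big\|\sum_ix_iA_i\Big\|\leq5\right\}.
\]

\begin{lem}\label{lem:density}
For any $w_1,\ldots,w_n\geq0$ of sum one, there is a smooth even probability density $f$ supported in $K$ such that $\sum_iw_i\int(\partial_if)^2/f\leq2$.
\end{lem}

\begin{proof}
We first construct a matrix that measures the scales relevant to the weights $w_i$. The map $\Phi(X)=\sum_iA_iXA_i$ preserves the cone of positive semi-definite matrices, and $\tr\Phi(X)\leq\nu^2\tr X$ on this cone. As in the iteration of Rubio de Francia from the theory of weights, set
\[
W=\sum_{l=0}^\infty(2\nu^2)^{-l}\Phi^l(W_0),\quad\mbox{ where }W_0=\sum_iw_iA_i^2+\frac{F^2}{d}I.
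\]
Then $W$ is positive definite, and
\begin{equation}\label{eq:W}
\sum_iw_iA_i^2\preceq W,\qquad \tr W\leq4F^2,\qquad \Phi(W)\preceq2\nu^2W.
\end{equation}
For $j\in\mathbb Z$, let $P_j$ be the spectral projection of $W$ for $(\Lambda^{-j-1},\Lambda^{-j}]$, and let $E_j=P_j+P_{j+1}$. Only finitely many of these are non-zero. With $T_i=\sum_{l\geq j+2}P_lA_iP_j$, we have
\begin{equation}\label{eq:split}
A_i=T_i+T_i^T+\sum_{|j-l|\leq1}P_jA_iP_l=T_i+T_i^T+\sum_jE_jA_iE_j-\sum_jP_jA_iP_j.
\end{equation}

The point of this splitting is that the $T_i$ are small from one side. Let $y$ be a unit vector, and put $y_j=\sum_{l\geq j+2}P_ly$. Since $P_j\preceq\Lambda^{j+1}W$, it follows from \eqref{eq:W} that
\[
\sum_i|T_i^Ty|^2=\sum_{i,j}|P_jA_iy_j|^2\leq\sum_j\Lambda^{j+1}\iprod{\Phi(W)y_j}{y_j}
\leq2\nu^2\sum_{l\geq j+2}\Lambda^{j+1-l}|P_ly|^2=\frac{2\nu^2}{\Lambda-1}.
\]
Denote the last number by $\rho^2$, and note that $\rho^2\leq\min\{\nu^2,1/\Lambda\}$. Also,
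\[
\sum_{i,j}|P_jA_i(P_{j-1}+P_j+P_{j+1})y|^2\leq3\nu^2.
\]
Thus, the first equation in \eqref{eq:split} and the triangle inequality give $\sum_i|T_iy|^2\leq(2+\sqrt3)^2\nu^2\leq s^2$.

Let $A_{ij}$ be the matrix $E_jA_iE_j$, considered as an operator on the range of $E_j$, and set
\[
B_i=\widehat T_i\oplus\bigoplus_j\widehat{A}_{ij}.
\]
As $A_{ij}^2\preceq E_jA_i^2E_j$, these matrices satisfy \eqref{eq:s}, and clearly $\nF{B_i}^2\leq6F^2$. Let $f$ be the density that they define in Section~\ref{sec:measure}. In the second form of \eqref{eq:split}, the terms $E_jA_iE_j$ with even $j$ form a block diagonal matrix, and so do those with odd $j$. It follows that $\|\sum x_iA_i\|\leq5\|\sum x_iB_i\|$, and hence $f$ is supported in $K$.

We apply Lemma~\ref{lem:triangular} to the first block, and Lemma~\ref{lem:band} to the others. By \eqref{eq:W}, we may take $\omega=\Lambda^{-j}$ for the $j$-th block, and
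\[
\sum_j\Lambda^{-j}\rank E_j\leq\Lambda^2\sum_j\tr(WE_j)\leq8\Lambda^2F^2.
\]
Since $e^{-1/(128s^2)}=\eta^6$ and $\beta=800/\eta$, inequality \eqref{eq:fisher} yields
\[
\sum_iw_i\int\frac{(\partial_if)^2}{f}\leq1+CF^2\left(\eta+\beta\Lambda^{-1}+\beta\Lambda^2\eta^6\right)\leq1+C'\tau^2\eta,
\]
where $C'$ is universal and does not depend on $c_0$. Finally, $\eta=(2+\tau^2)^{-1/(768c_0^2)}$, so $C'\tau^2\eta\leq1$ if $c_0$ is small enough.
\end{proof}

Let $\mathcal P$ be the convex set of even, compactly supported probability measures on $K$, and let $e_1,\ldots,e_n$ be the standard basis. If $\mu$ has the density $f$ of Lemma~\ref{lem:density}, then the Cauchy--Schwarz inequality gives
\[
\sum_iw_i\Delta(\mu,e_i/4)\leq\frac18\sum_iw_i\int|\partial_if|\leq\frac{\sqrt2}8.
\]
Conditioning $\mu$ on a large centered ball, we find $P\in\mathcal P$ with $\sum_iw_i\Delta(P,e_i/4)\leq1/4$. This holds for every choice of the $w_i$, and $\Delta(P,v)$ is convex in $P$. Therefore, no hyperplane separates the convex set
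\[
\{t\in\R^n:\mbox{ there is }P\in\mathcal P\mbox{ with }\Delta(P,e_i/4)\leq t_i\mbox{ for all }i\}
\]
from $(-\infty,1/3)^n$. So the two sets meet, that is, some $P\in\mathcal P$ satisfies $\Delta(P,e_i/4)<1/3$ for all $i$. By Lemma~\ref{lem:shift} with $v_i=e_i/24$, there are signs such that $(\theta_1,\ldots,\theta_n)/24\in K$. Thus,
\[
\norm{\sum_i\theta_iA_i}\leq120=\frac{480\nu}{s}=\frac{480}{c_0}\,\nu\sqrt{\ln(2+\tau^2)},
\]
as required.

\section{Upper bounds -- Proof of Theorem~\ref{thm:general}}\label{sec:upper}

We use the standard halving argument, as in \cite{FY17}. With a matrix $Q$, we associate the symmetric matrix $S(Q)=\widehat Q\oplus\gamma^{-1}\widehat Q^2$. If $Q$ is a value of some $Q_j$, then
\[
\nF{S(Q)}^2\leq4r\gamma^2\quad\mbox{ and }\quad S(Q)^2\preceq\widehat Q^2\oplus\widehat Q^2.
\]
Note also that $\big\|\frac1k\sum_j\gamma^{-1}\EE\widehat Q_j^2\big\|\leq2b$.

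Approximating the probabilities by dyadic rationals, we find an integer $L$ and, for every $j\in[k]$, a multiset of $2^L$ values of $Q_j$ with the following two properties. The average of all the $2^Lk$ matrices is within $\varepsilon/2$ of $A$, and the average of the corresponding matrices $\gamma^{-1}\widehat Q^2$ has norm at most $2b+1$.

At each step, we split every one of the $k$ multisets into pairs $\{Q,Q'\}$, and keep one member of each pair. If there are $m$ matrices in total before the step, then the average of the $S(Q)$ changes by $\frac1m\sum\pm(S(Q)-S(Q'))$, where the sum is over the pairs, and the signs are ours to choose. After $L$ steps, a single value of each $Q_j$ remains. By independence, this outcome has positive probability. It remains to make the total change of the average of the $Q$ at most $\varepsilon/2$.

Assume first that $k\geq C\gamma(1+b)\varepsilon^{-2}\ln(2+r\varepsilon^2)$, and put $b'=2b+2$. As long as the average of the $\gamma^{-1}\widehat Q^2$ has norm at most $b'$, we have
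\[
\norm{\sum(S(Q)-S(Q'))^2}\leq2\gamma b'm\quad\mbox{ and }\quad\nF{S(Q)-S(Q')}^2\leq16r\gamma^2.
\]
By Theorem~\ref{thm:signs}, we can make the change in this step at most
\[
C_1\sqrt{\frac{\gamma b'}{m}\ln\left(2+\frac{8r\gamma}{b'm}\right)}\leq C_2\sqrt{\frac{\gamma b'}{m}\ln(2+r\varepsilon^2)},
\]
where $C_1,C_2$ are universal, and we used that $m\geq k\geq\gamma b'/\varepsilon^2$. The sum of these bounds over $m=2k,4k,8k,\ldots$ is at most $\varepsilon/2$ if $C$ is large. In particular, by induction, the average of the $\gamma^{-1}\widehat Q^2$ has norm at most $b'$ at every step, and we are done.

Assume now that $k\geq C\gamma\sqrt{dr}/\varepsilon$. Banaszczyk's theorem \cite{Ban98} states that vectors of Euclidean norm at most $1/5$ have a signed sum in any given convex body of standard Gaussian measure at least $1/2$. A $d\times d$ matrix with independent standard Gaussian entries has expected norm at most $2\sqrt d$, so the body $\{X:\norm X\leq4\sqrt d\}$ qualifies. Since $\nF{Q-Q'}\leq2\gamma\sqrt r$, we can make the change of the average of the $Q$ at most $40\gamma\sqrt{dr}/m$ in each step. The total is at most $40\gamma\sqrt{dr}/k\leq\varepsilon/2$. Theorem~\ref{thm:general} is proved.

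\subsection{Proof of the upper bound in Theorem~\ref{thm:main}}
Let $I=\sum\alpha_iQ_i$ be a convex combination, and apply Theorem~\ref{thm:general} to independent copies of the random matrix that equals $Q_i$ with probability $\alpha_i$. We have $\nF{Q_i}^2\leq r\gamma^2$, and $b\leq1$, because $Q_i^2\preceq\gamma Q_i$.

\subsection{Proof of Corollary~\ref{cor:john}}
As in \cite{INP20}, we lift the vectors to $x_i=(u_i,1/\sqrt d)$ and $y_i=(v_i,1/\sqrt d)$, and set $Q_i=d\,x_i\otimes y_i$. By \eqref{eq:john}, $\sum\alpha_iQ_i$ is the identity on $\R^{d+1}$. Since $|u_i|\leq R$ and $|v_i|\leq1$, we have $|x_i|^2\leq5$, $|y_i|^2\leq2$ and $|x_i-y_i|^2\leq R^2-1$. So we may take $\gamma=4d$ and $r=1$. Moreover,
\[
Q_iQ_i^T+Q_i^TQ_i\preceq5d^2(x_i\otimes x_i+y_i\otimes y_i)=5d^2(x_i-y_i)\otimes(x_i-y_i)+5d(Q_i+Q_i^T).
\]
Averaging with the weights $\alpha_i$, we get $b\leq2+2d(R-1)$. Theorem~\ref{thm:general} provides a multiset $\sigma$ of size $k$ with $\|\frac1k\sum_{i\in\sigma}Q_i-I\|\leq\varepsilon$. The upper left $d\times d$ block, the last row and the last column of this matrix give the three inequalities.

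\section{The bounds are sharp -- Proof of the lower bounds}\label{sec:lower}

Let $d,r,\gamma,\varepsilon$ be as in Theorem~\ref{thm:main}. We borrow from \cite[Section~4]{INP20} the idea of using weights which are too small to be imitated by a short average.

\begin{lem}\label{lem:lower}
Let $U_1,\ldots,U_n$ be $h\times h$ partial isometries of rank at most $r$, where $2h\leq d$. Assume that $\sum_i\widehat U_i^2\preceq sI$ and $n\leq\gamma s$, and that $\norm{\sum_iz_iU_i}\geq\delta$ whenever $|z_i|\geq1$ for all $i\in[n]$. If $\varepsilon\leq\delta/(9s)$, then
\[
N(d,r,\gamma,\varepsilon)>\frac{\gamma\delta}{9\varepsilon}.
\]
\end{lem}

\begin{proof}
Set $k_0=\gamma\delta/(9\varepsilon)$, so that $k_0\geq\gamma s\geq n$. Pad the matrices $R_i=\frac\gamma2(\widehat U_i^2+\widehat U_i)$ with zeros to size $d\times d$. Each one is $\gamma$ times an orthogonal projection of rank at most $r$. We give each $R_i$ the weight $1/(2k_0)$. Next, we write $I$ as a sum of $\lceil d/r\rceil$ diagonal projections of rank at most $r$, multiply these by $\gamma$, and give each the weight $1/\gamma$. Both groups have total weight at most $1/2$, and we put the remaining weight on the zero matrix. The weighted average of this family is
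\[
A=I+\frac1{2k_0}\sum_iR_i,\quad\mbox{ and }\quad I\preceq A\preceq2I.
\]

Let $A'$ be the average of $k\leq k_0$ members of the family, in which $R_i$ occurs $n_i$ times. One of the off-diagonal blocks of $A'-A$ is
\[
\frac\gamma2\sum_i\left(\frac{n_i}k-\frac1{2k_0}\right)U_i.
\]
Whether $n_i=0$ or $n_i\geq1$, the number in parentheses has absolute value at least $1/(2k_0)$. Hence, $\norm{A'-A}\geq\gamma\delta/(4k_0)$.

Finally, multiply every member of the family by $A^{-1/2}$ on both sides. Ranks and norms do not increase, the weighted average becomes $I$, and any average of at most $k_0$ members is at distance at least $\gamma\delta/(8k_0)>\varepsilon$ from $I$.
\end{proof}

\subsection{Orthogonal blocks}
Let $\rho$ be the largest power of two not exceeding $\min\{r,d/2\}$, and set $q=\lfloor d/(2\rho)\rfloor$ and $h=q\rho$. Then $\rho\geq r/4$, $h\geq d/4$ and $q\leq\gamma$. The tensor products of the matrices
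\[
\begin{pmatrix}1&0\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
form a set $\mathcal O$ of $\rho^2$ orthogonal $\rho\times\rho$ matrices, which are pairwise orthogonal in the Hilbert--Schmidt inner product. Select
\[
s=\min\{h\rho,\lfloor1/(81\varepsilon^2)\rfloor\}
\]
of the $h\rho$ pairs $(l,O)\in\mathbb Z_q\times\mathcal O$. For each selected pair and each $j\in\mathbb Z_q$, take the $q\times q$ block matrix whose only non-zero block is $O$, in position $(j,j+l)$. We obtain $n=qs$ pairwise orthogonal partial isometries $U_i$ of rank $\rho$ with $\sum\widehat U_i^2=sI$. If all $|z_i|\geq1$, then
\[
\norm{\sum_iz_iU_i}^2\geq\frac1h\nF{\sum_iz_iU_i}^2\geq\frac{n\rho}h=s.
\]
Lemma~\ref{lem:lower} applies with $\delta=\sqrt s$, and yields $N\geq c\gamma\min\{\varepsilon^{-2},\sqrt{dr}/\varepsilon\}$. This proves Theorem~\ref{thm:main} when $r\varepsilon^2<8$.

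\subsection{Diagonal matrices}
Assume that $r\varepsilon^2\geq8$, and set
\[
p=\lfloor1/(324\varepsilon^2)\rfloor\geq1,\qquad t=\lfloor\log_2(r\varepsilon^2/4)\rfloor\geq1,\qquad M=400p.
\]
We need a well known Kashin type fact: there are $b_1,\ldots,b_M\in\{-1,1\}^p$ such that
\begin{equation}\label{eq:kashin}
\frac1M\sum_{j=1}^M|\iprod{b_j}{z}|\geq\frac{|z|}2\quad\mbox{ for all }z\in\R^p.
\end{equation}
To see this, choose the $b_j$ independently and uniformly. For a unit vector $z$, the mean of the left hand side is at least $1/\sqrt2$ by Khintchine's inequality. By symmetrization and the contraction principle \cite{LT91}, the expected maximum over unit vectors of its deviation from the mean is at most $\frac4M\EE|\sum_jb_j|\leq4\sqrt{p/M}=1/5$.

For $(l,i)\in[t]\times[p]$, let $U_{li}$ be the diagonal matrix whose rows are indexed by the pairs $(j,\theta)\in[M]\times\{-1,1\}^t$, and whose diagonal entries are $\theta_l(b_j)_i$. Its size is $h=M2^t\leq r/2$. Let $z_1,\ldots,z_t\in\R^p$ have all coordinates of absolute value at least one. Then, by \eqref{eq:kashin},
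\[
\norm{\sum_{l,i}(z_l)_iU_{li}}=\max_{j\in[M]}\sum_{l=1}^t|\iprod{b_j}{z_l}|\geq\frac12\sum_{l=1}^t|z_l|\geq\frac{t\sqrt p}2.
\]
Lemma~\ref{lem:lower} applies with $n=s=pt$ and $\delta=t\sqrt p/2$, and gives $N\geq c\gamma\varepsilon^{-2}\ln(2+r\varepsilon^2)$. This completes the proof of Theorem~\ref{thm:main}.

\subsection{Optimality of Theorem~\ref{thm:signs}}
If $F<2\nu$, then take $n\geq2\nu^2/F^2$, and let $A_i$ be the dilation of the column vector $\nu e_i/\sqrt n\in\R^n$. These matrices satisfy the hypotheses, and each signed sum has norm $\nu$.

If $F\geq2\nu$, then set $t=\lfloor\log_2(F^2/\nu^2)\rfloor$. For $l\in[t]$, let $A_l$ be the diagonal matrix with entries $\nu\theta_l/\sqrt t$, where $\theta$ runs over $\{-1,1\}^t$. We have $\sum A_l^2=\nu^2I$ and $\nF{A_l}\leq F$, and each signed sum has norm $\nu\sqrt t\geq c\nu\sqrt{\ln(2+F^2/\nu^2)}$.

\end{document}
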